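\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\cI{\mathcal I}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\supp{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Characteristic measures of subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A characteristic measure of a dynamical system is a probability measure
invariant under all its automorphisms. Frisch and Tamuz asked whether every
subshift has one. We show that every one-dimensional subshift, and more
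generally every expansive homeomorphism, has a characteristic measure of
maximal entropy. The reason is that the harmonic measures of its automorphism
group are invariant. On the other hand, there are
subshifts of $\Z^2$ with no characteristic measure. We settle the question for
every countable group: the answer is positive exactly when the group is locally
virtually cyclic.
\end{abstract}
\maketitle

\begin{flushleft}{\it {\bf Keywords:} Subshifts, automorphism groups, harmonic
measures, entropy, hyperbolic tilings}

{\it {\bf Subject Classification:} Dynamical systems, Ergodic theory}
\end{flushleft}

\section{Introduction}

The automorphisms of a dynamical system $(X,T)$ are the homeomorphisms of $X$
which commute with $T$. For a subshift they are the reversible cellular
automata on $X$, and they form a countable group which is often very large.
For instance, the automorphism group of a full shift contains free groups
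\cite{BLR} and distorted elements \cite{CS}. A group of this kind has no
obvious reason to preserve a probability measure. Frisch and Tamuz \cite{FT}
call {\em characteristic} a probability measure which is invariant under all
the automorphisms, and they ask whether every subshift carries one.

The answer is clear when the measure of maximal entropy is unique, as for a
mixing subshift of finite type \cite{Pa}. It is positive for the subshifts of
zero entropy \cite{FT}, where the automorphisms are subject to strong
constraints (see also \cite{CFKP}). Cyr and Kra \cite{CK} proved that it is
positive for the language stable subshifts, a generic class which contains
many examples of positive entropy. In the opposite direction, Frisch, Seward and
Zucker \cite{FSZ} constructed minimal flows with no characteristic measure, so
compactness and minimality do not suffice. To our knowledge, the question has
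remained open for an arbitrary subshift of $\Z$.

Hyperbolic tilings show how an invariant measure can fail to exist, and what
may replace it. Oyono-Oyono and Petite \cite{OP} colour the rows of the Penrose
hyperbolic tiling by the letters of a sequence. The horizontal translations
leave this sequence unchanged, while the dilation shifts it. The resulting hull
has no transverse invariant measure. They work instead with harmonic measures,
which always exist, and they describe these measures by disintegrating them
over the space of colours.

Our answer to the question of Frisch and Tamuz resembles this picture. We start from
a harmonic measure of a group of automorphisms and we disintegrate it over its
ergodic components, which play the part of the colours. If the measure were not
invariant, the automorphisms would keep bringing new information on the
component into view, as the dilation brings new rows to the origin. A window of
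length $n$ would then hold an amount of such information which is linear in $n$,
and this is impossible. Hence, for any expansive homeomorphism $T$, the
$T$-invariant harmonic measures are invariant (Theorem \ref{thm-stiff}). It
follows that {\em every expansive homeomorphism, and in particular every
subshift of $\Z$, has a characteristic measure of maximal entropy}
(Theorem \ref{thm-main}).

In higher dimension there is enough room to lay out all the coloured rows with a
finite alphabet, and the conclusion fails already for a subshift of $\Z^2$ with
zero entropy. This is the only kind of obstruction: {\em all the subshifts of a
countable group $G$ have a characteristic measure if and only if all the
finitely generated subgroups of $G$ are virtually cyclic}
(Theorem \ref{thm-groups}).

The next section gathers the definitions, and section 3 deals with harmonic
measures. The entropy estimates are established in section 4 and applied to
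expansive homeomorphisms in section 5. In section 6 we build subshifts with no
characteristic measure out of systems of rows. Such systems are constructed for
the groups of superpolynomial growth in section 7. The last section contains the
classification and two remaining questions.

\section{Background on automorphisms}

\subsection{Expansive homeomorphisms and subshifts}

All the spaces are non-empty, compact and metrizable, and all the measures are
Borel probability measures. We write $g\mu$ for the image of a measure $\mu$ by
a homeomorphism $g$. For a homeomorphism $T$ of $X$, we denote by $\Aut(X,T)$ its
centralizer in the group of homeomorphisms of $X$. Since $T\in\Aut(X,T)$, a
characteristic measure is $T$-invariant.

The homeomorphism $T$ is {\em expansive} if there is $c>0$ such that
$\sup_{i\in\Z}d(T^ix,T^iy)\geq c$ whenever $x\neq y$. By a theorem of Fathi
\cite[Theorem 5.1]{Fa}, there are then a compatible metric $d$ and constants
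$\lambda>1$ and $c>0$ such that
$$\max\big(d(Tx,Ty),\,d(T^{-1}x,T^{-1}y)\big)\geq\min\big(\lambda d(x,y),\,c\big)$$
for all $x,y$ in $X$. If $d(T^ix,T^iy)<c$ for $|i|\leq m$, the quantity
$\max_{|i|\leq k}d(T^ix,T^iy)$ is therefore multiplied by at least $\lambda$ at
each step from $k=0$ to $k=m$. Hence
\begin{equation}\label{equ-fathi}
d(T^ix,T^iy)<c\ \text{ for all }|i|\leq m\quad\Longrightarrow\quad
d(x,y)\leq c\lambda^{-m}.
\end{equation}

Let $G$ be a countable group and let $A$ be a finite alphabet. The group acts on
$A^G$ by $(hx)(g)=x(h^{-1}g)$, and a {\em subshift} of $G$ is a non-empty closed
invariant subset $X$ of $A^G$. Its automorphisms are the homeomorphisms of $X$
commuting with $G$. They form a group $\Aut(X)$, and a measure is characteristic
if it is invariant under this group. Each automorphism $\varphi$ is given by a
local rule: there is a finite {\em memory set} $M\subset G$ such that
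$\varphi(x)(g)$ is a fixed function of $(x(gf))_{f\in M}$. In particular
$\Aut(X)$ is countable. For $G=\Z$, the shift is an expansive homeomorphism.

\subsection{Coloured hyperbolic tilings}\label{subsec-penrose}

The Penrose hyperbolic tiling of the upper half plane is made of horizontal
rows, and the dilation $R:z\mapsto 2z$ sends each row onto the next one. In
\cite[Section 4]{OP}, a sequence $w$ defines a tiling $\cP(w)$ in which each row
is painted with one letter of $w$. If $\sigma$ denotes the shift, one has
\begin{equation}\label{equ-penrose}
R\cdot\cP(w)=\cP(\sigma w).
\end{equation}
Two features of this construction have analogues below. The whole sequence $w$ is an
invariant of the horizontal translations, although each tile carries a single
letter. Moreover, a map which moves every tile to a neighbouring row performs a
shift on this invariant.

\section{Harmonic measures}

Harmonic measures were introduced by Furstenberg \cite{Fu1} for group actions,
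where they are also called stationary, and by Garnett \cite{Ga} for foliations.
The two lemmas of this section are classical.

\begin{definition}
Let $p$ be a finitely supported probability on $\Aut(X,T)$. A measure $\mu$ on
$X$ is $p$-harmonic if $\mu=\sum_gp(g)\,g\mu$.
\end{definition}

\begin{lemma}\label{lem-exist}
Any non-empty compact convex set of measures which is preserved by the elements
of $\supp p$ contains a $p$-harmonic measure.
\end{lemma}
\begin{proof}
The map $\mu\mapsto\sum_gp(g)\,g\mu$ is continuous and affine, and it preserves
this set. Any accumulation point of the Ces\`aro averages of an orbit is a fixed
point.
\end{proof}

\begin{lemma}\label{lem-central}
If $p(T)>0$, then every $p$-harmonic measure is $T$-invariant.
\end{lemma}
\begin{proof}
We can assume $p(T)<1$. By the Krein--Milman theorem, it suffices to consider an
extreme point $\mu$ of the set of $p$-harmonic measures. The measure $T\mu$ is
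$p$-harmonic because $T$ is central, and we have $\mu\geq p(T)\,T\mu$. Thus $\mu$
is a proper convex combination of the $p$-harmonic measures $T\mu$ and
$(\mu-p(T)\,T\mu)/(1-p(T))$. Extremality gives $T\mu=\mu$.
\end{proof}

\section{The information on the ergodic component}

\subsection{Review on entropy}

We refer to \cite{Wa} for the basic properties of entropy. Partitions are finite
and Borel. For a partition $\alpha$, we set
$$\alpha_n=\bigvee_{|i|\leq n}T^{-i}\alpha.$$
Let $\cI$ be the $\sigma$-algebra of $T$-invariant Borel sets. For a
$T$-invariant measure $\mu$, we define
$$J_\mu(\alpha)=H_\mu(\alpha)-H_\mu(\alpha\mid\cI)\geq0.$$
This is the information that the atom of $\alpha$ containing a point gives on
the ergodic component of this point.

\begin{lemma}\label{lem-J}
Let $\mu$ be a $T$-invariant measure and let $\alpha$ and $\beta$ be partitions.
\begin{enumerate}
\item $J_\mu(\alpha)\leq J_\mu(\beta)+H_\mu(\alpha\mid\beta)$.
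\item $J_{g\mu}(\alpha)=J_\mu(g^{-1}\alpha)$ for every $g$ in $\Aut(X,T)$.
\item The map $\nu\mapsto H_\nu(\alpha\mid\cI)$ is affine on the set of
$T$-invariant measures.
\item $J_\mu(\alpha_n)/n$ tends to $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The chain rule gives
\begin{align*}
J_\mu(\alpha\vee\beta)-J_\mu(\alpha)
 &=H_\mu(\beta\mid\alpha)-H_\mu(\beta\mid\alpha\vee\cI)\geq0,\\
J_\mu(\alpha\vee\beta)-J_\mu(\beta)
 &=H_\mu(\alpha\mid\beta)-H_\mu(\alpha\mid\beta\vee\cI)\leq H_\mu(\alpha\mid\beta),
\end{align*}
which proves the first point. The second one holds because $g^{-1}\cI=\cI$.

For a Borel set $E$, let $f_E=\limsup_N\frac1N\sum_{i<N}\chi_E\circ T^i$. By the
ergodic theorem, this single function is a version of the conditional
expectation of $\chi_E$ on $\cI$ for every $T$-invariant measure $\nu$. Hence
$$H_\nu(\alpha\mid\cI)=\int\sum_{E\in\alpha}-f_E\log f_E\,d\nu,$$
and the third point follows.

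Finally, let $\mu=\int\mu_x\,d\mu(x)$ be the ergodic decomposition of $\mu$, so
that $H_\mu(\alpha_n\mid\cI)=\int H_{\mu_x}(\alpha_n)\,d\mu(x)$. By bounded
convergence,
$$\lim_n\frac{J_\mu(\alpha_n)}{2n+1}
=h_\mu(T,\alpha)-\int h_{\mu_x}(T,\alpha)\,d\mu(x).$$
The right hand side vanishes by the theorem of Jacobs on the ergodic
decomposition of entropy \cite[Theorem 8.4]{Wa}.
\end{proof}

\subsection{A partition adapted to the automorphisms}

For a subshift of $\Z$, the next lemma is immediate. One takes for $\alpha$ the
partition according to the letter at the origin, and then $\delta(r)=0$ as soon
as $[-r,r]$ is a memory set for each $g^{-1}$. In general, we use the standard
device of a partition with thin boundary.

\begin{lemma}\label{lem-partition}
Let $T$ be expansive, let $\mu$ be a $T$-invariant measure and let $E$ be a
finite subset of $\Aut(X,T)$. There is a partition $\alpha$ such that the largest
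diameter of an atom of $\alpha_n$ tends to $0$, and such that
$$\delta(r)=\sup_{n\geq0,\ g\in E}H_\mu(\alpha_n\mid g^{-1}\alpha_{n+r})$$
tends to $0$ as $r$ goes to infinity.
\end{lemma}
\begin{proof}
We can assume that $E$ contains the identity. We use the metric of equation
(\ref{equ-fathi}) and we set $\epsilon_m=c\lambda^{-m}$. By uniform continuity,
there is $c'>0$ such that $d(gx,gy)<c'$ implies $d(x,y)<c$ for all $g$ in $E$.

For $x$ in $X$ and $\rho>0$, let
$C_m(x,\rho)=\{z:\,|d(x,z)-\rho|\leq\epsilon_m\}$. Fubini's theorem gives
$$\int_0^\infty\sum_m\mu(C_m(x,\rho))\,d\rho\leq\sum_m2\epsilon_m<\infty.$$
We can thus cover $X$ by finitely many open balls, with centres $x_l$ and radii
$\rho_l<c'/3$, in such a way that the sets $C_m=\bigcup_lC_m(x_l,\rho_l)$ satisfy
$\sum_m\mu(C_m)<\infty$. Let $\alpha$ be the partition generated by these balls.
Its atoms have diameter less than $c'$.

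Let $g$ be in $E$. If $x$ and $y$ lie in the same atom of $g^{-1}\alpha_m$, then
$d(gT^ix,gT^iy)<c'$ for $|i|\leq m$, and equation (\ref{equ-fathi}) gives
$d(x,y)\leq\epsilon_m$. For $g$ the identity, this proves the first assertion.
Moreover, an atom of $g^{-1}\alpha_m$ which meets two atoms of $\alpha$ meets one
of the balls and also its complement. It is therefore contained in $C_m$, and we
get
$$H_\mu(\alpha\mid g^{-1}\alpha_m)\leq\mu(C_m)\log|\alpha|.$$
For $|i|\leq n$, the partition $T^ig^{-1}\alpha_{n+r}$ refines
$g^{-1}\alpha_{n+r-|i|}$. Since $\mu$ is $T$-invariant, it follows that
$$H_\mu(\alpha_n\mid g^{-1}\alpha_{n+r})
\leq\sum_{|i|\leq n}H_\mu(\alpha\mid g^{-1}\alpha_{n+r-|i|})
\leq2\log|\alpha|\sum_{m\geq r}\mu(C_m).$$
This bound depends neither on $n$ nor on $g$, and it tends to $0$.
\end{proof}

\section{Characteristic measures of an expansive homeomorphism}

Let $p$ be a finitely supported probability on $\Aut(X,T)$ and let $\mu$ be a
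$T$-invariant $p$-harmonic measure. For a partition $\beta$, we set
$$\Delta(\beta)=H_\mu(\beta)-\sum_gp(g)H_{g\mu}(\beta).$$
If we draw $g$ according to $p$ and then $x$ according to $g\mu$, this number is
the mutual information between $g$ and the atom of $\beta$ containing $x$. Thus
$\Delta(\beta)$ is non-negative and does not decrease when $\beta$ is refined. It
vanishes only if all the measures $g\mu$, for $g$ in $\supp p$, agree with $\mu$
on the atoms of $\beta$. Its supremum over $\beta$ is the entropy considered by
Furstenberg in \cite{Fu1}.

\begin{proposition}\label{prop-identity}
For every partition $\beta$, we have
$$J_\mu(\beta)=\Delta(\beta)+\sum_gp(g)\,J_\mu(g^{-1}\beta).$$
\end{proposition}
\begin{proof}
Each $g\mu$ is $T$-invariant and $\mu$ is their average. By point (3) of lemma
\ref{lem-J}, we have
$H_\mu(\beta\mid\cI)=\sum_gp(g)H_{g\mu}(\beta\mid\cI)$. Hence
$J_\mu(\beta)=\Delta(\beta)+\sum_gp(g)J_{g\mu}(\beta)$, and we conclude by point
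(2) of the same lemma.
\end{proof}

\begin{theorem}\label{thm-stiff}
Let $T$ be an expansive homeomorphism of $X$ and let $p$ be a finitely supported
probability on $\Aut(X,T)$. Then every $T$-invariant $p$-harmonic measure is
invariant under each element of $\supp p$. If $p(T)>0$, this holds for every
$p$-harmonic measure.
\end{theorem}
\begin{proof}
The second assertion follows from the first one and from lemma
\ref{lem-central}. Let $\mu$ be $T$-invariant and $p$-harmonic, and let $\alpha$
be the partition given by lemma \ref{lem-partition} for $E=\supp p$. Suppose that
$g\mu\neq\mu$ for some $g$ in $E$. The atoms of $\alpha_n$ become uniformly
small, so these two measures differ on an atom of some $\alpha_{n_0}$. Then
$\epsilon=\Delta(\alpha_{n_0})$ is positive. Choose $r\geq\max(n_0,1)$ such that
$\delta(r)\leq\epsilon/2$.

For every $n\geq0$ and every $g$ in $E$, point (1) of lemma \ref{lem-J} gives
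$$J_\mu(g^{-1}\alpha_{n+r})\geq J_\mu(\alpha_n)-\epsilon/2.$$
We also have $\Delta(\alpha_{n+r})\geq\epsilon$. Proposition \ref{prop-identity},
applied to $\beta=\alpha_{n+r}$, now yields
$$J_\mu(\alpha_{n+r})\geq J_\mu(\alpha_n)+\epsilon/2.$$
Hence $J_\mu(\alpha_{kr})\geq k\epsilon/2$ for all $k$. This contradicts point
(4) of lemma \ref{lem-J}.
\end{proof}

In the terminology of \cite{Fu2}, the action on $X$ of any finitely generated
group of automorphisms containing $T$ is thus stiff, for each finitely supported
probability which generates it and charges $T$.

\begin{remark}
For a subshift, the same computation with $H_\mu$ in place of $J_\mu$ only gives
$\epsilon\leq2r\,h_\mu(T)$. This recovers the zero entropy case of \cite{FT}.
Subtracting $H_\mu(\,\cdot\mid\cI)$ removes the linear term, and it leaves the
harmonicity relation intact because this term is affine in the measure.
\end{remark}

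\begin{theorem}\label{thm-main}
Let $T$ be an expansive homeomorphism of a compact metric space $X$. Every
non-empty compact convex set of $T$-invariant measures which is preserved by
$\Aut(X,T)$ contains a characteristic measure. In particular, $(X,T)$ has a
characteristic measure of maximal entropy. This applies to every subshift of
$\Z$.
\end{theorem}
\begin{proof}
Let $\mathcal M$ be such a set and let $E$ be a non-empty finite subset of
$\Aut(X,T)$. By lemma \ref{lem-exist}, the set $\mathcal M$ contains a harmonic
measure for the uniform probability on $E$. By theorem \ref{thm-stiff}, this
measure is invariant under $E$. The closed sets $\{\mu\in\mathcal M:\,g\mu=\mu\}$,
for $g$ in $\Aut(X,T)$, thus have the finite intersection property. They have a
common point by compactness.

The entropy map of an expansive homeomorphism is affine and upper
semi-continuous \cite[Theorems 8.1 and 8.2]{Wa}, and it is preserved by the
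automorphisms. We can therefore take for $\mathcal M$ the set of measures of
maximal entropy.
\end{proof}

In other words, a group of homeomorphisms of a compact metric space preserves a
measure as soon as it commutes with one expansive homeomorphism. The examples of
\cite{FSZ} show that expansiveness cannot be replaced by minimality.

\section{Examples}

We now construct subshifts with no characteristic measure, which resemble the
tilings of section \ref{subsec-penrose}. The rows are placed inside the acting
group, and a cellular automaton plays the part of the dilation.

\subsection{Coloured rows}

\begin{definition}\label{def-rows}
A system of rows in a countable group $G$ is a sequence $(D_k)_{k\geq0}$ of
subsets of $G$ for which there exist a finite symmetric set $F\subset G$,
containing the identity $e$, and an integer $K$ such that
\begin{enumerate}
\item $G=D_0F$;
\item $D_k\subset D_{k+1}F$ and $D_{k+1}\subset D_kF$ for all $k\geq0$;
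\item each element of $G$ belongs to at most $K$ of the sets $D_k$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem-subgroup}
If a subgroup $H$ of $G$ has a system of rows $(D_k)$, then so has $G$. It
suffices to take the sets $\bigcup_t tD_k$, where $t$ runs through
representatives of the cosets $tH$.
\end{remark}

There is no such system in $\Z$. The row $D_k$ would have lower density at least
a constant times $1/(k+1)$, and the harmonic series diverges. This is the
combinatorial counterpart of theorem \ref{thm-main}.

\begin{proposition}\label{prop-rows}
If $G$ has a system of rows, then some subshift of $G$ has three automorphisms of
order two with no common invariant measure.
\end{proposition}
\begin{proof}
Let $\Xi$ be the set of sequences $w$ in $\{1,2,3\}^\N$ such that
$w_k\neq w_{k+1}$ for all $k\geq0$. For $s$ in $\{1,2,3\}$, we set
$$s\cdot w=\begin{cases}(w_1,w_2,\ldots)&\text{if }w_0=s,\\
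(s,w_0,w_1,\ldots)&\text{otherwise.}\end{cases}$$
This is an involution of $\Xi$, and $s\cdot w$ begins with $s$ if and only if $w$
does not.

A {\em tile} is a pair $(g,k)$ with $g\in D_k$. We number the tiles above a given
$g$ by increasing values of $k$. The {\em address from $g$} of the $i$-th tile
above $gf$, for $f$ in $F$, is the pair $(f,i)$. There are at most $K|F|$
addresses. Using conditions (1) and (2), we choose once and for all
\begin{itemize}
\item for each $g$ in $G$, a tile $(gf,0)$, the {\em base} of $g$;
\item for each tile $(g,k)$, a tile $(gf,k+1)$, its {\em upper neighbour};
\item for each tile $(g,k)$ with $k\geq1$, a tile $(gf,k-1)$, its {\em lower
neighbour},
\end{itemize}
where $f\in F$ in each case.

For $w$ in $\Xi$, we give the colour $w_k$ to all the tiles of the $k$-th row.
Let $x_w$ be the configuration whose value at $g$ is the following data: the
address of the base of $g$ and, for each tile above $g$, its colour and the
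addresses of its neighbours. The integers $k$ are not recorded, so the alphabet
is finite. Let $X$ be the closure of the set of all $hx_w$, for $h$ in $G$ and $w$
in $\Xi$. It is a subshift.

For $s$ in $\{1,2,3\}$, consider the local rule which keeps all the addresses and
changes the colours above $g$ as follows. If the base of $g$ has colour $s$, each
tile takes the colour of its upper neighbour. Otherwise each tile takes the
colour of its lower neighbour, or the colour $s$ when it has none. This rule has
memory set $F$. It defines a continuous equivariant map $\varphi_s$ on $X$, and
in analogy with equation (\ref{equ-penrose}) we have
$$\varphi_s(x_w)=x_{s\cdot w}.$$
By density, $\varphi_s$ preserves $X$ and $\varphi_s^2$ is the identity.

Let $X_s$ be the closed and open set of the points of $X$ for which the base of
$e$ has colour $s$. The sets $X_1,X_2,X_3$ form a partition of $X$, and $hx_w$
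belongs to $X_s$ exactly when $w_0=s$. By density again, $\varphi_s$ exchanges
$X_s$ and its complement. A measure invariant under the three maps $\varphi_s$
would give mass $1/2$ to each of the three sets $X_s$, which is absurd.
\end{proof}

\subsection{Rows in the plane}

The rows are given in $\Z^2$ by the levels of an
H-tree, a classical layout from circuit design \cite{MR}.

\begin{proposition}\label{prop-plane}
The group $\Z^2$ has a system of rows.
\end{proposition}
\begin{proof}
For $j\geq0$ and $a$ in $\Z$, let $d_j(a)$ be the distance from $a$ to the set of
odd multiples of $2^{j+1}$. Then $d_j(a)=2^j$ if and only if $a$ is an odd
multiple of $2^j$. Let $k_j=2^{j+1}-2$. For $0\leq t<2^j$, we set
\begin{align*}
D_{k_j+t}&=\{(a,b):\,d_j(a)=2^j-t,\ d_j(b)=2^j\},\\
D_{k_j+2^j+t}&=\{(a,b):\,d_j(a)=0,\ d_j(b)=2^j-t\}.
\end{align*}
This defines $D_k$ for all $k\geq0$, and both formulas remain true for $t=2^j$.
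Hence two consecutive rows are at Hausdorff distance $1$. The row $D_0$ consists
of the points with odd coordinates, so conditions (1) and (2) hold with
$F=\{-1,0,1\}^2$. If $(a,b)$ belongs to a row of the first kind, then $b$
determines $j$, and then $a$ determines $t$. For a row of the second kind, $a$
determines $j$, and then $b$ determines $t$. Condition (3) thus holds with $K=2$.
\end{proof}

\begin{corollary}\label{cor-plane}
There is a subshift of $\Z^2$ with zero entropy and with no characteristic
measure.
\end{corollary}
\begin{proof}
In the proof of proposition \ref{prop-rows}, let us always choose the first
suitable $f$ for a fixed order on $F$. Let $r=2^j$. The rows $D_k$ with $k<k_j$
are invariant under $2r\Z^2$. The other ones lie on the lines where one
coordinate is a multiple of $r$. Away from the $F$-neighbourhood of these lines,
the value of $x_w$ at a point depends only on this point modulo $2r$ and on
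$w_0,\ldots,w_{k_j-1}$. The neighbourhood meets a square of side $r$ in $O(r)$
points. The subshift has therefore $e^{O(r)}$ patterns on such a square.
\end{proof}

\section{Rows in a group of superpolynomial growth}

A group of fast growth need not contain $\Z^2$, and we construct its rows by a
probabilistic argument. We use the local lemma of Erd\H os and Lov\'asz in the
following form \cite[Chapter 5]{AS}. Consider finitely many events determined by
independent random variables. Suppose that each of them has probability at most
$\epsilon$ and shares variables with at most $N$ other events. If
$3\epsilon(N+1)\leq1$, then with positive probability none of them occurs.

Throughout this section, $G$ is finitely generated and endowed with a left
invariant word metric. We denote by $B(r)$ the ball of radius $r$ around $e$, and
we assume that
\begin{equation}\label{equ-growth}
|B(r)|\geq r^{3000}\quad\text{for all large }r.
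\end{equation}
The rows will be the successive positions of a family of walks, called wires.
There are wires of all scales. Each wire ends by joining a wire of the next
scale, and wires of very different scales are kept apart.

\subsection{The scales}

We fix $m=1000$ and $K_0=200$. Let $n_0$ be a large number and let
$n_{j+1}=n_j^{1.01}$. All the estimates below hold for every $j\geq0$ once $n_0$
is large enough. We set
$$\rho_j=n_j^{0.001},\qquad L_j=\lceil n_j^{0.1}\rceil,\qquad
I_j=\{L_j+1,\ldots,2L_j\},$$
so that $2L_j+2\rho_j\leq L_{j+1}$. Let $U_j$ and $V_j$ be the smallest balls
around $e$ with at least $n_j$ and $n_j^2$ elements respectively. They have
$O(n_j)$ and $O(n_j^2)$ elements, and equation (\ref{equ-growth}) gives
$$U_j\subset U_{j+1}\subset V_j\subset B(\rho_j).$$

We fix a geodesic ray $\gamma:\N\to G$ with $\gamma(0)=e$ and, for each $v$ in
$G$, a geodesic $[v]$ from $e$ to $v$. For $v$ in $V_j$, we define
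$$\Phi'_j(v)=\gamma(\{0,\ldots,2L_{j+1}\})\cup\gamma(2L_j)[v],\qquad
\Phi_j(v)=\Phi'_j(v)\cup\gamma(2L_j)\,v\,U_{j+1}.$$
Then we have
\begin{equation}\label{equ-phi}
|\Phi'_j(v)|\leq n_j^{0.11},\qquad|\Phi_j(v)|\leq n_j^{1.02},\qquad
\Phi_j(v)\subset B(2L_{j+1}).
\end{equation}
Finally, we define by induction on $j$ the finite sets
$$S_j=\{e\}\cup\bigcup_{0\leq i\leq j-m}Q_i^{-1}Q_i,\qquad
Q_j=\bigcup_{v\in V_j}U_j\,\gamma(I_j)^{-1}\,\Phi_j(v)\,S_j.$$
They satisfy
\begin{equation}\label{equ-SQ}
|S_j|\leq n_j^{0.01},\quad S_j\subset B(L_j),\quad|Q_j|\leq n_j^5,\quad
Q_j\subset B(4L_{j+1}).
\end{equation}
Indeed, the bounds on $Q_j$ follow from those on $S_j$ and from equation
(\ref{equ-phi}). The bounds on $S_j$ follow from those on the previous $Q_i$,
because $1.01^m>20000$.

\subsection{The wires}

Let $N$ be a positive integer. By descending induction on $j=N,\ldots,0$, we
shall construct sets $\cW_j\subset G\times V_j$ and associate to each $(y,v)$ in
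$\cW_j$ a walk in $y\Phi_j(v)$, called a {\em wire of scale $j$}. We denote by
$O_j$ the set of points visited by the wires of scale at least $j+m$. We require
the following properties.
\begin{enumerate}
\item[(a)] For every $x$ in $G$, there are $(y,v)$ in $\cW_j$ and $t$ in $I_j$
such that $y\gamma(t)\in xU_j$.
\item[(b)] Every $x$ in $G$ belongs to $y\Phi_j(v)S_j$ for fewer than $K_0$
elements $(y,v)$ of $\cW_j$.
\item[(c)] For every $(y,v)$ in $\cW_j$, the set $y\Phi_j(v)S_j$ is disjoint from
$O_j$.
\end{enumerate}

Let us first describe the wire of an element $(y,v)$ of $\cW_j$. At the times
$k=0,\ldots,2L_j$, it is at $y\gamma(k)$. If $j=N$, it stops there. If $j<N$,
apply property (a) at scale $j+1$ to the point $z=y\gamma(2L_j)v$. We get a wire
of scale $j+1$ and a time $t$ in $I_{j+1}$ at which this wire is at a point $z'$
of $zU_{j+1}$. We extend our walk along $y\gamma(2L_j)[v]$ up to $z$, and then
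along a geodesic from $z$ to $z'$. Its length $\ell$ is now at most
$2L_j+2\rho_j<t$. We delay it by inserting $t-\ell$ steps at time $2L_j$: it goes
on along $y\gamma$ for $\lfloor(t-\ell)/2\rfloor$ steps, comes back, and rests
for one step if $t-\ell$ is odd.

The resulting wire ends at $z'$ at time $t$, which is the time at which the wire
of scale $j+1$ passes there. It stays in $y\Phi_j(v)$, it is contained in the
union of three geodesics, and it visits each point at most five times.

\begin{lemma}\label{lem-obstacle}
Suppose that the wires of scale greater than $j$ have been constructed and
satisfy (b) and (c). Then $|O_j\cap xQ_j|\leq n_j^{0.11}$ for every $x$ in $G$.
\end{lemma}
\begin{proof}
Suppose that the wire of some $(y,v)\in\cW_i$, with $i\geq j+m$, visits a point
$z$ of $xQ_j$. Then
$$xQ_j\subset zQ_j^{-1}Q_j\subset y\Phi_i(v)S_i.$$
By property (c), no wire of scale at least $i+m$ meets $xQ_j$. By property (b),
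fewer than $K_0$ wires of scale $i$ meet it. Altogether, at most $mK_0$ wires of
scale at least $j+m$ meet $xQ_j$. This set has diameter at most $8L_{j+1}$, so
each of these wires visits at most $3(8L_{j+1}+1)$ of its points. The result
follows, since $L_{j+1}=\lceil n_j^{0.101}\rceil$.
\end{proof}

\begin{lemma}\label{lem-step}
Under the same assumption, there is a set $\cW_j$ satisfying (a), (b) and (c).
\end{lemma}
\begin{proof}
We write $n=n_j$. Say that a pair $(y,v)\in G\times V_j$ is {\em free} if
$y\Phi_j(v)S_j$ is disjoint from $O_j$, and that it {\em covers} $x$ if
$y\gamma(t)\in xU_j$ for some $t$ in $I_j$.

Let us first count the free pairs which cover a given $x$. Choose $(u,t,v)$
uniformly in $U_j\times I_j\times V_j$ and set $y=xu\gamma(t)^{-1}$. Then $(y,v)$
covers $x$, and $y\Phi_j(v)S_j\subset xQ_j$. When $t$ and $v$ are fixed, the point
$yg$ is uniformly distributed on at least $n$ points, for each $g$ in
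$\Phi'_j(v)S_j$. When $u$ and $t$ are fixed, the point $y\gamma(2L_j)vg$ is
uniformly distributed on at least $n^2$ points, for each $g$ in $U_{j+1}S_j$. By
lemma \ref{lem-obstacle} and equations (\ref{equ-phi}) and (\ref{equ-SQ}), the
probability that $(y,v)$ is not free is at most
$$n^{0.12}\cdot\frac{n^{0.11}}{n}+n^{1.03}\cdot\frac{n^{0.11}}{n^2}\leq\frac12.$$
For a given $y$, the point $\gamma(t)$ lies in $y^{-1}xU_j$, which has diameter
at most $2\rho_j$, and $t$ determines $u$. Each pair $(y,v)$ thus comes from at
most $2\rho_j+1$ triples. Hence the number of free pairs covering $x$ is at least
$$\frac{|U_j|\,L_j\,|V_j|}{2(2\rho_j+1)}\geq n^{1.09}|V_j|.$$

We now put each free pair in $\cW_j$ independently with probability
$n^{-1.08}/|V_j|$. Property (c) holds by construction. The probability that (a)
fails at $x$ is at most $\exp(-n^{0.01})\leq n^{-10}$. There are at most
$n^{1.03}|V_j|$ pairs with $x\in y\Phi_j(v)S_j$, so the expected number of such
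pairs in $\cW_j$ is at most $n^{-0.05}$. The probability that (b) fails at $x$ is
therefore at most $n^{-0.05K_0}=n^{-10}$.

These two events depend only on the pairs $(y,v)$ with $y\in xY$, where
$$Y=U_j\gamma(I_j)^{-1}\cup\bigcup_{v\in V_j}(\Phi_j(v)S_j)^{-1}.$$
Since $|Y|\leq n^4$, each event shares variables with at most $2n^8$ other ones.
By the local lemma, any finite family of these events can be avoided. Each event
is open in the compact space of sets of free pairs, so all of them can be avoided
at once.
\end{proof}

\begin{proposition}\label{prop-growth}
A finitely generated group satisfying equation (\ref{equ-growth}) has a system of
rows.
\end{proposition}
\begin{proof}
For each $N$, lemma \ref{lem-step} provides wires of scales $0,\ldots,N$. Let
$D_k^N$ be the set of the positions at time $k$ of those wires whose length is at
least $k$. Let $F=B(2L_0+\rho_0)$ and $K=5mK_0$. They do not depend on $N$.

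Property (a) at scale $0$ gives $G=D_0^NF$. Since every wire starts at time $0$,
we have $D^N_{k+1}\subset D^N_kF$. A wire of scale $j<N$ ends at a time
$k\leq2L_{j+1}$, at the position occupied at this time by a wire of scale $j+1$.
The latter is longer than $2L_{j+1}$ if $j+1<N$, and it has length $2L_N$
otherwise. Hence $D^N_k\subset D^N_{k+1}F$ for $k<2L_N$. By property (c), the
scales of the wires visiting a given point lie among $m$ consecutive integers. By
property (b), there are at most $mK_0$ such wires. The point therefore belongs to
at most $K$ of the sets $D^N_k$.

Along a subsequence of the integers $N$, the characteristic function of each
$D^N_k$ converges pointwise to that of a set $D_k$. As $F$ is finite, the three
conditions of definition \ref{def-rows} pass to the limit.
\end{proof}

\section{The groups whose subshifts have a characteristic measure}

We count finite groups among the virtually cyclic groups. A group is {\em locally
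virtually cyclic} if all its finitely generated subgroups are virtually cyclic.
We use the theorem of Gromov \cite{Gr} in the form given by van den Dries and
Wilkie \cite{DW}: a finitely generated group such that $|B(r)|\leq r^d$, for some
$d$ and infinitely many $r$, is virtually nilpotent.

\begin{theorem}\label{thm-groups}
For a countable group $G$, the following assertions are equivalent.
\begin{enumerate}
\item Every subshift of $G$ has a characteristic measure.
\item Every subshift of $G$ has a characteristic measure which is $G$-invariant.
\item The group $G$ is locally virtually cyclic.
\end{enumerate}
\end{theorem}
\begin{proof}
It is clear that (2) implies (1). Suppose that $G$ has a finitely generated
subgroup $H$ which is not virtually cyclic. If $H$ is virtually nilpotent, it
contains a non-cyclic torsion-free nilpotent group, and hence a copy of $\Z^2$.
Otherwise $H$ satisfies equation (\ref{equ-growth}). In both cases $G$ has a
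system of rows, by propositions \ref{prop-plane} and \ref{prop-growth} and by
remark \ref{rem-subgroup}. Proposition \ref{prop-rows} then shows that (1) fails.

Assume now (3), and let $X\subset A^G$ be a subshift. Let
$\varphi_1,\varphi_2,\ldots$ be an enumeration of its automorphisms. Choose an
increasing sequence of finitely generated subgroups $H_n$, with union $G$, such
that $H_n$ contains memory sets of $\varphi_i$ and $\varphi_i^{-1}$ for all
$i\leq n$. The restrictions to $H_n$ of the points of $X$ form a subshift $X_n$ of
$H_n$, and $\varphi_1,\ldots,\varphi_n$ induce automorphisms of $X_n$.

We claim that $X_n$ has an $H_n$-invariant characteristic measure $\mu_n$. If
$H_n$ is finite, we take the uniform measure. Otherwise, let $t$ generate an
infinite cyclic subgroup of finite index in $H_n$. Then $t$ acts expansively on
$X_n$, and theorem \ref{thm-main} gives a measure $\mu$ invariant under $t$ and
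under $\Aut(X_n)$. The measure $h\mu$ depends only on the coset $h\langle
t\rangle$, and it is again invariant under $\Aut(X_n)$. We take for $\mu_n$ the
average of these finitely many measures.

Lift $\mu_n$ to a measure on $X$, and let $\nu$ be an accumulation point of these
lifts. Let $f$ be a function on $X$ depending on finitely many coordinates, and
let $\varphi$ be an automorphism or an element of $G$. For large $n$, both $f$ and
$f\circ\varphi$ factor through $X_n$, and they have the same integral for $\mu_n$.
Thus $\varphi\nu=\nu$, which proves (2).
\end{proof}

The crossed product $C(X)\rtimes_r\Aut(X)$ has a tracial state if and only if $X$
has a characteristic measure. It therefore always has one for a subshift of $\Z$,
whereas the subshifts of section 6 give traceless algebras, like the hyperbolic
tilings of \cite{OP}. These subshifts are not minimal, since the sets $X_s$ are
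invariant under the shift, and the equality of the colours along a row is not
imposed by a local rule. We do not know whether a minimal subshift of $\Z^2$, or
a subshift of finite type of $\Z^2$, can fail to have a characteristic measure.

\end{document}
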